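\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{defi}{Definition}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\operatorname{E}}
\newcommand{\pE}{\widetilde{\operatorname{E}}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\trace}{\operatorname{trace}}
\newcommand{\rank}{\operatorname{rank}}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator*{\minimize}{minimize}
\DeclareMathOperator*{\argmin}{arg\,min}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\Xs}{X^\star}
\newcommand{\row}{\mathrm{row}}
\newcommand{\col}{\mathrm{col}}
\newcommand{\eps}{\varepsilon}

\title{Global Optimality in Low-rank Matrix Recovery with a Constant Fraction of Adversarial Outliers}
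\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the recovery of an $n\times m$ matrix of rank at most $r$, where $n\ge m$, from a random subset of its entries. Some of the observed entries are overwritten by an adversary who sees both the matrix and the subset. Existing exact recovery guarantees allow only a fraction $O(1/r)$ of each row and column to be overwritten. We show that a constant fraction can be corrected in polynomial time. For random singular subspaces and $r\le\sqrt{m/\log m}$, our method uses the optimal order $n(r+\log n)$ of entries, amplifies arbitrary additional noise by only a constant, and needs no assumption on the singular values. It rests on a three-factor parameterization whose outer factors are certified to shrink sparse vectors. For fully observed matrices, a related formulation has no spurious local minima, and we correct a fraction $\min\{1,\sqrt n/r\}$, up to logarithms, at every rank up to a constant multiple of $m$. A lower bound against low-degree polynomials matches this fraction for square matrices. In comparison, principal component pursuit can fail at the fraction $1/\sqrt r$ for every choice of its parameter.
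\end{abstract}

\section{Introduction}
Many estimation tasks lead to the program
\begin{equation}\label{eq:general}
\minimize_{X\in\R^{n\times m}} f(X)\quad\text{subject to}\quad \rank(X)\le r .
\end{equation}
Zhu, Li, Tang and Wakin~\cite{zhu} identified a general class of such programs that can be solved globally. They assume that $f$ has a critical point $\Xs$ of rank at most $r$, and that its restricted smoothness and strong convexity constants are within a factor $1.5$ of each other. A balanced factored form of~\eqref{eq:general} then has no spurious local minima. The tolerance in this condition is a constant, which depends neither on the rank nor on the singular values of $\Xs$. For this reason $O(nr)$ Gaussian measurements are enough to meet it.

Robust principal component analysis (PCA) and matrix completion are among the applications that motivate~\cite{zhu}. Both are instances of the model
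\begin{equation}\label{eq:model}
Y_{ij}=\Xs_{ij}+S^\star_{ij}+N_{ij},\qquad (i,j)\in\Omega,
\end{equation}
where $\Omega$ is the set of observed positions, $S^\star$ is a sparse matrix of outliers, and $N$ is noise. Restricted strong convexity fails in this model. A matrix with one nonzero entry has rank one, and an objective that ignores this entry has no curvature in its direction.

The usual repair is to assume that $\Xs$ is $\mu$-incoherent. The constant tolerance is then lost: the known guarantees allow adversarial outliers in only a fraction $O(1/(\mu r))$ of each row and column~\cite{hsu,netrapalli,cgj}. This fraction is optimal over all incoherent matrices, because such a matrix may itself consist of small blocks. That example says nothing about a typical low-rank matrix. We therefore ask whether a typical matrix can be recovered efficiently with a constant oversampling factor \emph{and} a constant fraction of adversarial outliers.

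\subsection{Summary of Results}
We answer this question affirmatively for ranks up to about the square root of the dimension, and we give evidence that this range is the best possible. The guarantee holds under a deterministic condition on the singular subspaces (Definition~\ref{def:spread}), which random subspaces satisfy.

\begin{thm}[informal]\label{thm:informal}
Let $\Xs$ be an $n\times n$ matrix with uniformly random $r$-dimensional column and row spaces and arbitrary singular values, where $r\le\sqrt{n/\log n}$. Reveal $O(n(r+\log n))$ random entries. Then let an adversary overwrite a small constant fraction of the revealed entries in every row and column. With high probability, a polynomial-time method started at zero converges linearly to $\Xs$. Any additional noise is amplified by at most a constant factor.
\end{thm}

\begin{remark}
The sample size, the outlier fraction and the noise amplification are each optimal up to a constant factor. The formal statements are Theorem~\ref{thm:main} and Corollary~\ref{cor:completion}.
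\end{remark}

\begin{remark}
When all entries are observed, we also treat ranks up to a constant multiple of $n$. The table lists outlier fractions for the random model of Theorem~\ref{thm:informal}, with constants and logarithms omitted.
\begin{center}
\begin{tabular}{lll}
\hline
Earlier guarantees & $1/r$ & \cite{hsu,netrapalli}\\
Principal component pursuit can fail above & $1/\sqrt r$ & Proposition~\ref{prop:pcp}\\
Achieved here in polynomial time & $\min\{1,\sqrt n/r\}$ & Corollary~\ref{cor:pca}\\
Low-degree polynomials fail above & $\sqrt n/r$ & Proposition~\ref{prop:lowdeg}\\
Achieved here with unlimited computation & $1$ & Corollary~\ref{cor:pca}\\
\hline
\end{tabular}
\end{center}
\end{remark}

\begin{remark}
Our results concern what is possible in polynomial time. The methods solve large semidefinite programs, and the constants are far from optimized. The lower bound applies to a restricted class of algorithms and is not a proof of hardness for all of them.
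\end{remark}

\subsection{Related Works}
For well-conditioned objectives, the landscape theory developed in~\cite{zhu} and related papers now has sharp constants; see McRae and Zhang~\cite{mcrae}. With dense Gaussian measurements, a constant fraction of outliers can also be handled~\cite{lzsv}. Neither result covers the entrywise model~\eqref{eq:model}.

Exact recovery results for~\eqref{eq:model} fall into two groups. If the outliers have \emph{random} positions, convex programming corrects a constant fraction of them~\cite{clmw}, even with missing entries~\cite{xli,cjsc}. For \emph{arbitrary} positions, a line of work starting with~\cite{cspw} reaches the fraction $O(1/(\mu r))$ by convex~\cite{hsu,cjsc} and nonconvex~\cite{netrapalli} methods. The guarantees for the factored problem in~\cite{yi,gjz} lose further powers of the condition number. The closest result with missing entries is that of Cherapanamjeri, Gupta and Jain~\cite{cgj}. It uses $\mu^2r^2n$ entries up to logarithms, and tolerates a fraction $O(1/(\mu r))$ of outliers fixed before sampling. Klopp, Lounici and Tsybakov~\cite{klopp} allow arbitrary outliers, but their error bounds do not vanish with the noise. We know of no earlier polynomial-time exact recovery guarantee for a constant fraction of adversarial outliers when the rank grows polynomially with $n$.

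Without outliers, nonconvex methods complete incoherent matrices from $\mu rn$ entries up to logarithms~\cite{cly}. Kelner et al.~\cite{kelner} use a regularity condition on the singular subspaces that is similar in spirit to ours. They obtain $nr^{1+o(1)}$ samples, with noise amplification about $r^{3/2}$.

Several of our tools come from other settings. Sum-of-squares certificates for fourth moments were introduced in~\cite{bbhksz}. They were applied to finding sparse vectors in subspaces in~\cite{bks} and to robust moment estimation in~\cite{kss}. Convex sets of relaxed projectors appear in robust subspace recovery~\cite{lmtz}, and trimming by row and column quantiles appears in~\cite{yi}. For $r>\sqrt n$ we prove a variant of the sparse singular value certificates of Diakonikolas, Hopkins, Pensia and Tiegel~\cite{dhpt}, using their idea of bounding a trace by the norm of a structured random matrix. Our lower bound adapts a calculation of Mao and Wein~\cite{maowein}. Chen~\cite{chen} gave an earlier computational barrier for robust PCA, based on matrices that are themselves sparse. The new ingredients here are the factorization through certified convex sets and the proof that it contracts globally.

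Section~\ref{sec:prelim} defines the condition on the subspaces. Section~\ref{sec:main} states the methods, the theorems and their applications. Section~\ref{sec:proof} proves the theorems, and the probabilistic estimates are collected in the appendices.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notation}
We assume $n\ge m\ge3$. We write $\|\cdot\|$ for the Euclidean norm of a vector and the spectral norm of a matrix. The Frobenius and nuclear norms are $\|\cdot\|_F$ and $\|\cdot\|_*$. The symbol $\avg$ denotes the uniform average over an index. We use the averaged norms
\[
|x|_q=\big(\avg_i|x_i|^q\big)^{1/q},\qquad |H|_q=\big(\avg_{i,j}|H_{ij}|^q\big)^{1/q},
\]
which increase with $q$. Thus $|H|_2=\|H\|_F/\sqrt{nm}$ for $H\in\R^{n\times m}$. The rows and columns of $H$ are $H_{i\cdot}$ and $H_{\cdot j}$. The orthogonal projector onto a subspace $U$ is $P_U$, and $\calP_\Omega$ sets the entries outside $\Omega$ to zero. The letters $c$ and $C$ denote positive universal constants that may change between occurrences. A polynomial is \emph{SOS} if it is a sum of squares of polynomials.

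\subsection{Spread Subspaces}
\begin{defi}[Incoherence]
An $r$-dimensional subspace $U\subset\R^n$ is $\mu$-incoherent if $(P_U)_{ii}\le\mu r/n$ for all $i$.
\end{defi}

\begin{defi}[Spread, after~\cite{bbhksz}]\label{def:spread}
A subspace $U\subset\R^n$ is $K$-spread if $K^4|x|_2^4-|P_Ux|_4^4$ is an SOS polynomial in $x$.
\end{defi}

We always have $\mu,K\ge1$. Every vector $u$ in a $K$-spread subspace satisfies $|u|_4\le K|u|_2$. Hence $u$ cannot concentrate on a fraction of the coordinates much smaller than $K^{-4}$. The next result is proved in Appendix~\ref{app:spread}.

\begin{prop}\label{prop:spread}
Let $U\subset\R^n$ have dimension $r$.
\begin{enumerate}
\item[(a)] If $U$ is $\mu$-incoherent, then it is $(\mu r)^{1/4}$-spread.
\item[(b)] Let $U$ be uniformly random, with $r^2\log n\le n$. With probability tending to one as $n\to\infty$, it is $C$-spread and $\mu$-incoherent with $\mu r=C(r+\log n)$.
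\end{enumerate}
\end{prop}

\section{Problem Formulation and Main Results}\label{sec:main}
\subsection{Problem Formulation}
Fix unknown $r$-dimensional subspaces $U\subset\R^n$ and $V\subset\R^m$. The target is any matrix with $\Xs=P_U\Xs P_V$, so its rank may be smaller than $r$. Each position belongs to $\Omega$ independently with probability $p$. Let $\calS_\eps$ be the set of matrices supported on $\Omega$ that have at most $\eps pm$ nonzero entries in each row and at most $\eps pn$ in each column. We observe~\eqref{eq:model} with $S^\star\in\calS_\eps$.

The main difficulty is that the outliers may form a block that is both sparse and of low rank. A rank constraint does not keep such a block out of the estimate. We therefore use the parameterization
\[
X=AZB^\T,
\]
where $Z$ is a rough estimate of $\Xs$, and $A$ and $B$ play the roles of $P_U$ and $P_V$. The factor $A$ ranges over
\[
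\calA_n=\Big\{A\in\R^{n\times n}:\ \|A\|\le1,\ \ \max_i\|A_{i\cdot}\|^2\le\frac{\mu r}{n},\ \ K^4|x|_2^4-|A^\T x|_4^4\text{ is SOS}\Big\},
\]
and $B$ ranges over $\calA_m$. The last constraint is quartic in $A$, but it is nevertheless tractable.

\begin{prop}\label{prop:convex}
The set $\calA_n$ is compact and convex, and it has a semidefinite representation of size polynomial in $n$. It contains $P_U$ whenever $U$ is $\mu$-incoherent and $K$-spread. Every $A\in\calA_n$ satisfies
\begin{equation}\label{eq:hyper}
|Ay|_2\le K|y|_{4/3}\qquad\text{for all }y\in\R^n.
\end{equation}
\end{prop}
\begin{proof}
Put $z=A^\T x$ and introduce variables $w,y\in\R^n$. Then
\[
\avg_i\Big[y_i^2-2y_iw_iz_i+\frac{w_i^4}2\Big]+\frac{K^4|x|_2^4}2
=\avg_i\Big[(y_i-w_iz_i)^2+\frac{(w_i^2-z_i^2)^2}2\Big]+\frac{K^4|x|_2^4-|z|_4^4}2 .
\]
If the last term is SOS, then so is the left side. The converse follows by substituting $w_i=z_i$ and $y_i=z_i^2$. The left side has degree four in $(x,y,w)$, and its coefficients are affine in $A$. Requiring it to be SOS is therefore a semidefinite constraint. The two norm constraints are also semidefinite, and the SOS cone is closed. The claim about $P_U$ follows from $\|(P_U)_{i\cdot}\|^2=(P_U)_{ii}$. Finally, \eqref{eq:hyper} is the dual of the inequality $|A^\T x|_4\le K|x|_2$.
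\end{proof}

To measure the fit to the data, put $\omega_{ij}=1/p$ on $\Omega$ and $\omega_{ij}=0$ elsewhere, and define the seminorms
\[
\|H\|_\row=\Big(\avg_i\big(\avg_j\omega_{ij}|H_{ij}|\big)^2\Big)^{1/2},\qquad
\|H\|_\col=\Big(\avg_j\big(\avg_i\omega_{ij}|H_{ij}|\big)^2\Big)^{1/2}.
\]

\noindent\textbf{Algorithm 1.} The inputs are the data, the parameters $p,\mu r,K,\eps$, a bound $R\ge\|\Xs\|_F$, and a number of rounds $T$. Set $X_0=0$ and $e_t=2^{-t}R/\sqrt{nm}$. For $t=0,\dots,T-1$, do the following.
\begin{enumerate}
\item \emph{Trim.} In each row, find the $\lfloor\eps pm\rfloor$ observed entries with the largest values of $|Y_{ij}-(X_t)_{ij}|$, or all observed entries if there are fewer. Replace $Y_{ij}$ by $(X_t)_{ij}$ at these positions, and call the result $Y^\row$. Form $Y^\col$ from $Y$ in the same way, using $\lfloor\eps pn\rfloor$ entries in each column.
\item \emph{Fit the middle factor.} Let $Z$ minimize $\sum_{(i,j)\in\Omega}|Y^\row_{ij}-Z_{ij}|$ subject to
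\[
|Z-X_t|_2\le e_t,\qquad \|Z-X_t\|_*\le8e_t\sqrt{\mu rnm}.
\]
\item \emph{Fit the outer factors.} Choose
\[
A\in\argmin_{A'\in\calA_n}\|Y^\row-A'Z\|_\row,\qquad
B\in\argmin_{B'\in\calA_m}\|Y^\col-ZB'^\T\|_\col .
\]
\item \emph{Update.} Set $X_{t+1}=AZB^\T$. If $|X_{t+1}-X_t|_2>2e_t$, stop and return $\widehat X=X_t$.
\end{enumerate}
If the algorithm does not stop early, it returns $\widehat X=X_T$.

\subsection{Main Results}
Our main theorem states that Algorithm~1 converges globally, with a tolerance for outliers that depends only on $K$.

\begin{thm}\label{thm:main}
Let $U$ and $V$ be $\mu$-incoherent and $K$-spread. Put $\eps=(160K^3)^{-4}$, and suppose that
\begin{equation}\label{eq:rate}
pm\ge C\eps^{-2}\big(\mu r+\sqrt{\mu r}\,\log n\big).
\end{equation}
Then the following holds with probability at least $1-4n^{-2}$ over $\Omega$. For every $\Xs=P_U\Xs P_V$ with $\|\Xs\|_F\le R$, every $S^\star\in\calS_\eps$ and every $N$, the output of Algorithm~1 satisfies
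\begin{equation}\label{eq:error}
\|\widehat X-\Xs\|_F\le2^{-T}R+CK^6\,\frac{\|\calP_\Omega(N)\|_F}{\sqrt p}.
\end{equation}
\end{thm}

\begin{remark}
The event in Theorem~\ref{thm:main} depends only on $\Omega$, $U$ and $V$. The outliers, the noise and the singular values may all be chosen after $\Omega$ is drawn. The algorithm is not told the noise level or the exact rank.
\end{remark}

\begin{remark}
Each round solves three convex programs of polynomial size. We state the results for exact minimizers. The convergence proofs use minimality only through a comparison with one feasible point, so approximate minimizers suffice. The ellipsoid method supplies these in time polynomial in the input size and in $T$.
\end{remark}

When $p=1$, one outer factor is enough, and we can also describe the landscape. Call a matrix $A\in\R^{k\times k}$ \emph{$\eps$-damping} if $\|A\|\le1$ and $\|Ay\|\le\|y\|/150$ for every $y$ with at most $3\eps k$ nonzero entries.

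We need a clipping operator. For $H\in\R^{n\times m}$, let $a_i$ be the $(2\lfloor\eps m\rfloor+1)$-th largest magnitude in row $i$. Let $b_j$ be the $(2\lfloor\eps n\rfloor+1)$-th largest magnitude in column $j$. The matrix $\operatorname{clip}(H)$ is obtained by reducing the magnitude of each $H_{ij}$ to at most $\max\{a_i,b_j\}$.

\begin{thm}\label{thm:full}
Let $p=1$ and $\eps\le1/3$. Let $\calA$ be a compact convex set of $\eps$-damping matrices that contains $P_U$. Suppose that $P_V$ is $\eps$-damping and that $S^\star\in\calS_\eps$.
\begin{enumerate}
\item[(a)] If $N=0$, then the function
\[
\rho(A)=\min_{S\in\calS_\eps}\|(I-A)(Y-S)\|_F
\]
has no spurious local minima on $\calA$. At every local minimizer we have $\rho(A)=0$, and the inner minimum is attained only at $S=S^\star$.
\item[(b)] For every $N$ and every starting point $X_0$, the iteration
\[
Z_t=X_t+\operatorname{clip}(Y-X_t),\qquad A_t\in\argmin_{A\in\calA}\|Z_t-AZ_t\|_F,\qquad X_{t+1}=A_tZ_t
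\]
satisfies $\|X_t-\Xs\|_F\le2^{-t}\|X_0-\Xs\|_F+33\|N\|_F$.
\end{enumerate}
\end{thm}

\begin{remark}\label{rem:K4}
A vector with at most $3\eps n$ nonzero entries satisfies $|y|_{4/3}\le(3\eps)^{1/4}|y|_2$. By~\eqref{eq:hyper}, Theorem~\ref{thm:full} therefore applies to $K$-spread subspaces whenever $\eps\le cK^{-4}$. One takes $\calA=\calA_n$ without the constraint on the rows. By Proposition~\ref{prop:spread}(a), this contains the classical guarantee $\eps\le c/(\mu r)$.

The order $K^{-4}$ is optimal. An $n\times n$ matrix consisting of a single $k\times k$ block of ones has $K^4=n/k$. When $\eps=k/n$, it cannot be distinguished from a corrupted zero matrix.
\end{remark}

\subsection{Stylized Applications}
In the first two applications, each of $U$ and $V$ is uniformly distributed. They are independent of $\Omega$, but they may depend on each other. ``With high probability'' means with probability tending to one as $m\to\infty$.

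\subsubsection{Robust Matrix Completion}
For random subspaces, $K$ is a constant and the second term of~\eqref{eq:rate} can be improved. The proof is in Appendix~\ref{app:dev}.

\begin{cor}\label{cor:completion}
There are universal constants $K$, $\eps$ and $C$ with the following property. If $r^2\log m\le m$ and $pnm\ge Cn(r+\log n)$, then with high probability~\eqref{eq:error} holds simultaneously for all $\Xs$, $S^\star$ and $N$ as in Theorem~\ref{thm:main}. Here Algorithm~1 is run with $\mu r$ equal to a constant multiple of $r+\log n$.
\end{cor}

This sample size is necessary even without outliers. Every row needs at least $r$ observations, and for $p\le1/2$ order $n\log n$ samples are needed to reach every row. The noise term is also unavoidable. The choice $N=-\Xs$ makes $\Xs$ indistinguishable from zero, and $\E\|\calP_\Omega(\Xs)\|_F^2=p\|\Xs\|_F^2$.

\subsubsection{Robust PCA}
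Call a set $\calA$ \emph{tractable} if the minimization in Theorem~\ref{thm:full}(b) can be carried out in polynomial time. The following result is proved in Appendix~\ref{app:pca}.

\begin{cor}\label{cor:pca}
Let $p=1$ and $r\le cm$. In each of the following cases there is a set $\calA$, not depending on $U$ or $V$, for which the hypotheses of Theorem~\ref{thm:full} on $\calA$ and $P_V$ hold with high probability:
\begin{enumerate}
\item[(a)] $\eps=c$;
\item[(b)] $\eps=c$ and $r^2\log n\le n$, with $\calA$ tractable;
\item[(c)] $\eps=\min\{1,\sqrt n/r\}/\log^3n$, with $\calA$ tractable.
\end{enumerate}
\end{cor}

The standard convex relaxation, principal component pursuit, cannot match these guarantees.

\begin{prop}\label{prop:pcp}
Let $n=m$, $p=1$ and $N=0$. Let $\Xs$ be any matrix of rank $r$ with equal nonzero singular values. Let $S^\star$ be a $k\times k$ block of ones with $k>n/\sqrt r$. Then there is no $\lambda\ge0$ for which $\Xs$ minimizes $\|X\|_*+\lambda\sum_{i,j}|Y_{ij}-X_{ij}|$.
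\end{prop}
\begin{proof}
Suppose that $\Xs$ is a minimizer. Comparison with $X=0$ gives
\[
\|\Xs\|_*\le\lambda\sum_{i,j}|\Xs_{ij}|\le\lambda n\|\Xs\|_F,
\]
so $\lambda\ge\sqrt r/n$. Comparison with $X=Y$ gives $\lambda k^2\le\|S^\star\|_*=k$. Together these imply $k\le n/\sqrt r$, a contradiction.
\end{proof}

We next show that the fraction $\sqrt n/r$ is a barrier for low-degree polynomials. Let $n=m$ and $2\le r\le n$, and consider two distributions of $Y$.
\begin{itemize}
\item Under $\mathbb P_0$, we have $Y=\Xs=HH^\T$, where $H\in\R^{n\times r}$ is standard Gaussian.
\item Under $\mathbb P_1$, we have $Y=GG^\T+vv^\T$ and $\Xs=GG^\T$, where $G\in\R^{n\times(r-1)}$ is standard Gaussian. Independently, each $v_i$ is drawn from $\mathcal N(0,2/\eps)$ with probability $\eps/2$ and is zero otherwise.
\end{itemize}
If $\eps n\to\infty$, both are instances of our model with high probability. Any exact recovery algorithm distinguishes them, since its output equals $Y$ only in the first case.

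\begin{prop}\label{prop:lowdeg}
Let $D\ge1$, $\eps\le1$ and $\eps r\ge8D\sqrt n$. Every polynomial $\phi$ of degree at most $D$ in the entries of $Y$ satisfies
\[
|\E_1\phi-\E_0\phi|\le\frac{8D\sqrt n}{\eps r}\sqrt{\operatorname{Var}_0\phi}\,.
\]
\end{prop}

The proof is in Appendix~\ref{app:lowdeg}. Failure of all polynomials of superlogarithmic degree is a standard form of evidence for computational hardness~\cite{maowein}. Here it occurs within a polylogarithmic factor of the fraction in Corollary~\ref{cor:pca}(c). By Corollary~\ref{cor:pca}(a), the obstacle is not a lack of information.

\subsubsection{Separable Objectives}
Finally, we return to~\eqref{eq:general} with $f(X)=\sum_{(i,j)\in\Omega}\ell_{ij}(X_{ij})$. No upper bound on the curvature is needed, and $\Xs$ need not be a critical point of $f$.

\begin{cor}
Assume the setting of Theorem~\ref{thm:main}. Let $\Omega_0\subset\Omega$ be such that $\Omega\setminus\Omega_0$ is the support of a matrix in $\calS_\eps$. Suppose that $\ell_{ij}$ is differentiable and $\alpha$-strongly convex for $(i,j)\in\Omega_0$; the other losses are arbitrary. Run Algorithm~1 with $Y_{ij}$ equal to a minimizer of $\ell_{ij}$, or to zero if there is none. On the event of Theorem~\ref{thm:main},
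\[
\|\widehat X-\Xs\|_F\le2^{-T}R+\frac{CK^6}{\alpha\sqrt p}\Big(\sum_{(i,j)\in\Omega_0}\ell'_{ij}(\Xs_{ij})^2\Big)^{1/2}.
\]
\end{cor}
\begin{proof}
On $\Omega_0$, strong convexity gives $|Y_{ij}-\Xs_{ij}|\le|\ell'_{ij}(\Xs_{ij})|/\alpha$. Treat these differences as $N$ and the remaining ones as $S^\star$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:full}}\label{sec:proof}
The proof of Theorem~\ref{thm:main} follows one round of the algorithm. Trimming reduces the effect of the outliers to a small multiple of the current error. The middle factor then has a small error in $|\cdot|_{4/3}$, although its error in $|\cdot|_2$ need not have improved. By~\eqref{eq:hyper}, the outer factors convert the first kind of bound into the second. The data force these factors to leave $\Xs$ almost unchanged.

\subsection{Supporting Results}
Since $\Omega$ is reused and is known to the adversary, we need estimates that hold uniformly over all errors the algorithm can produce. We measure such errors by
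\begin{align*}
\gamma_\row(H)&=\inf\{|G|_2+|F|_2:\ H=AG+F,\ A\in\calA_n,\ F=FP_V\},\\
\gamma_\col(H)&=\inf\{|G|_2+|F|_2:\ H=GB^\T+F,\ B\in\calA_m,\ F=P_UF\},
\end{align*}
where $\inf\emptyset=\infty$. We write $\|H\|_{2,1}=(\avg_i|H_{i\cdot}|_1^2)^{1/2}$ for the fully observed version of $\|H\|_\row$. Each statement about rows below has a counterpart for columns, obtained by transposition.

\begin{lem}\label{lem:dev}
Under the hypotheses of Theorem~\ref{thm:main}, the following statements and their column counterparts hold with probability at least $1-4n^{-2}$.
\begin{enumerate}
\item[(a)] For all $H\in\R^{n\times m}$ and $\tau\in[0,\infty)^n$,
\[
\Big(\avg_i\big[\avg_j(\omega_{ij}-1)(|H_{ij}|-\tau_i)_+\big]^2\Big)^{1/2}\le\eps\big(\gamma_\row(H)+|\tau|_2\big).
\]
In particular, $\big|\|H\|_\row-\|H\|_{2,1}\big|\le\eps\gamma_\row(H)$.
\item[(b)] For all $H$, we have $|H|_1\le\avg_{i,j}\omega_{ij}|H_{ij}|+\eps\|H\|_*/\sqrt{\mu rnm}$.
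\item[(c)] For all $i$, we have $\avg_j\omega_{ij}\le2$.
\end{enumerate}
\end{lem}

Lemma~\ref{lem:dev} is proved in Appendix~\ref{app:dev}. The rest of the argument is deterministic.

\begin{lem}\label{lem:det}
Let $V$ be $K$-spread, and let $A\in\calA_n$ and $B\in\calA_m$.
\begin{enumerate}
\item[(a)] For all $E$, we have $\|AE\|_{2,1}\le K|E|_{4/3}$ and $|AEB^\T|_2\le K^2|E|_{4/3}$.
\item[(b)] If $F=FP_V$, then $|F|_2\le K^2\|F\|_{2,1}$.
\item[(c)] For all $H$, we have $\|H\|_*\le\sqrt{\mu rnm}\,\gamma_\row(H)$.
\end{enumerate}
\end{lem}
\begin{proof}
Minkowski's inequality and~\eqref{eq:hyper} give
\[
\big(\avg_i|(AE)_{i\cdot}|_{4/3}^2\big)^{1/2}\le\big(\avg_j|AE_{\cdot j}|_2^{4/3}\big)^{3/4}\le K|E|_{4/3}.
\]
The left side is at least $\|AE\|_{2,1}$. By~\eqref{eq:hyper} for $B$, it is also at least $|AEB^\T|_2/K$. This proves (a).

For $v\in V$, H\"older's inequality gives $|v|_2^3\le|v|_1|v|_4^2\le K^2|v|_1|v|_2^2$. Applying this to the rows of $F$ proves (b).

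For (c), use $\|AG\|_*\le\|A\|_F\|G\|_F\le\sqrt{\mu r}\|G\|_F$ and $\|F\|_*\le\sqrt r\|F\|_F$.
\end{proof}

\begin{lem}\label{lem:trim}
Assume the event of Lemma~\ref{lem:dev}. Suppose that $H=\Xs-X_t$ satisfies $|H|_2\le e$ and $\gamma_\row(H)\le8e$. Then
\[
\|Y^\row-\Xs\|_\row\le8\sqrt\eps\,e+\|N\|_\row .
\]
\end{lem}
\begin{proof}
Fix a row $i$. Let $J_i$ be its trimmed positions and $O_i$ its corrupted positions, and put $Q=Y-X_t$. On the observed positions, $Y^\row-\Xs$ equals $-H$ on $J_i$, equals $Q-H$ on $O_i\setminus J_i$, and equals $N$ elsewhere. We have $|O_i\setminus J_i|\le|J_i\setminus O_i|$, and $J_i$ holds the largest residuals. Therefore
\[
\sum_{j\in O_i\setminus J_i}|Q_{ij}|\le\sum_{j\in J_i\setminus O_i}|Q_{ij}|=\sum_{j\in J_i\setminus O_i}|H_{ij}+N_{ij}| .
\]
Let $H'$ be the restriction of $H$ to the positions $J_i\cup O_i$ in each row $i$. It follows that
\[
\|Y^\row-\Xs\|_\row\le2\|H'\|_\row+\|N\|_\row .
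\]
Each row of $H'$ has at most $2\eps pm$ nonzero entries. With $\tau_i=|H_{i\cdot}|_2/\sqrt\eps$, this gives
\[
\avg_j\omega_{ij}|H'_{ij}|\le2\eps\tau_i+\avg_j\omega_{ij}(|H_{ij}|-\tau_i)_+ .
\]
The inequality $(|h|-\tau)_+\le h^2/(4\tau)$ shows that $\avg_j(|H_{ij}|-\tau_i)_+\le\sqrt\eps\,|H_{i\cdot}|_2/4$. By Lemma~\ref{lem:dev}(a),
\[
\|H'\|_\row\le\tfrac94\sqrt\eps\,e+\eps\big(8e+e/\sqrt\eps\big)\le4\sqrt\eps\,e. \qedhere
\]
\end{proof}

The last lemma is the contraction step for fully observed matrices.

\begin{lem}\label{lem:proj}
Assume the hypotheses of Theorem~\ref{thm:full}. Let $Z=\Xs+D+N$ with $D\in\calS_{3\eps}$, and let $A$ minimize $\|Z-AZ\|_F$ over $\calA$. Then
\[
\|AZ-\Xs\|_F\le\tfrac15\|D\|_F+16\|N\|_F .
\]
\end{lem}
\begin{proof}
Put $G=D+N$, $\Delta=AZ-\Xs$ and $g=\|D\|_F/150+\|N\|_F$. The damping property, applied to the columns and to the rows of $D$, gives $\|AG\|_F\le g$ and $\|GP_V\|_F\le g$. Comparison with $P_U$ gives
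\[
\|G-\Delta\|_F=\|Z-AZ\|_F\le\|(I-P_U)G\|_F\le\|G\|_F .
\]
Hence $\|\Delta\|_F^2\le2\langle G,\Delta\rangle$ and $\|\Delta\|_F\le2\|G\|_F$. Since $\Xs(I-P_V)=0$, we have $\Delta=\Delta P_V+AG(I-P_V)$. Thus
\[
\|\Delta\|_F^2\le2g\|\Delta\|_F+2g\|G\|_F\le6g\big(\|D\|_F+\|N\|_F\big)\le\big(\tfrac15\|D\|_F+16\|N\|_F\big)^2. \qedhere
\]
\end{proof}

\subsection{The Formal Proofs}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
We work on the event of Lemma~\ref{lem:dev}. Put
\[
\theta=\eps^{1/4}=\frac1{160K^3},\qquad \nu=\max\{\|N\|_\row,\|N\|_\col\}.
\]
Consider the property
\begin{equation}\label{eq:invariant}
|X_t-\Xs|_2\le e_t,\qquad\gamma_\row(X_t-\Xs)\le8e_t,\qquad\gamma_\col(X_t-\Xs)\le8e_t .
\end{equation}
It holds at $t=0$, because $\Xs=\Xs P_V=P_U\Xs$. We show that it passes from $t$ to $t+1$ whenever $\nu\le\theta^2e_t$. Write $e=e_t$.

\smallskip\noindent\textbf{The trimmed data.} Lemma~\ref{lem:trim} and its column counterpart give
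\begin{equation}\label{eq:trimmed}
\|Y^\row-\Xs\|_\row\le9\theta^2e,\qquad\|Y^\col-\Xs\|_\col\le9\theta^2e .
\end{equation}

\smallskip\noindent\textbf{The middle factor.} By~\eqref{eq:invariant} and Lemma~\ref{lem:det}(c), $\Xs$ is feasible in Step~2. Hence $E=Z-\Xs$ satisfies $|E|_2\le2e$ and $\|E\|_*\le16e\sqrt{\mu rnm}$. The minimality of $Z$ gives
\[
\avg_{i,j}\omega_{ij}|E_{ij}|\le2\avg_{i,j}\omega_{ij}|Y^\row_{ij}-\Xs_{ij}|\le18\theta^2e .
\]
By Lemma~\ref{lem:dev}(b), $|E|_1\le18\theta^2e+16\theta^4e\le20\theta^2e$. H\"older's inequality now yields
\begin{equation}\label{eq:middle}
|E|_{4/3}\le(|E|_1|E|_2)^{1/2}\le7\theta e .
\end{equation}

\smallskip\noindent\textbf{The outer factors.} For every $A'\in\calA_n$ we have $\gamma_\row(A'E)\le2e$. Lemmas~\ref{lem:dev}(a) and~\ref{lem:det}(a) therefore give
\begin{equation}\label{eq:uniform}
\|A'E\|_\row\le7K\theta e+2\theta^4e\le8K\theta e .
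\end{equation}
The projector $P_U$ is feasible in Step~3, and $P_UZ=\Xs+P_UE$. By~\eqref{eq:trimmed} and~\eqref{eq:uniform},
\[
\|Y^\row-AZ\|_\row\le9\theta^2e+8K\theta e\le9K\theta e .
\]
Put $F=(A-I)\Xs$. The identity $F=(AZ-Y^\row)+(Y^\row-\Xs)-AE$ shows that $\|F\|_\row\le18K\theta e$. On the other hand, $F=FP_V$, so Lemmas~\ref{lem:dev}(a) and~\ref{lem:det}(b) give
\[
\|F\|_\row\ge(K^{-2}-\theta^4)|F|_2\ge\frac{|F|_2}{2K^2}.
\]
The same argument applies to $F'=\Xs(B-I)^\T$, which satisfies $F'=P_UF'$. We conclude that
\begin{equation}\label{eq:outer}
|F|_2\le36K^3\theta e,\qquad|F'|_2\le36K^3\theta e .
\end{equation}

\smallskip\noindent\textbf{The update.} We have
\begin{equation}\label{eq:update}
X_{t+1}-\Xs=A(EB^\T+F')+F=(AE+F)B^\T+F' .
\end{equation}
By Lemma~\ref{lem:det}(a), \eqref{eq:middle} and~\eqref{eq:outer},
\[
|X_{t+1}-\Xs|_2\le7K^2\theta e+72K^3\theta e\le e/2 .
\]
The two representations in~\eqref{eq:update} bound both $\gamma_\row$ and $\gamma_\col$ of the new error by
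\[
|E|_2+|F|_2+|F'|_2\le4e=8e_{t+1}.
\]
This proves~\eqref{eq:invariant} at $t+1$. Also $|X_{t+1}-X_t|_2\le3e/2$, so the algorithm does not stop in this round.

\smallskip\noindent\textbf{The output.} If $\nu\le\theta^2e_t$ for all $t<T$, then $|\widehat X-\Xs|_2\le e_T$. Otherwise let $s$ be the first index with $\theta^2e_s<\nu$. Then~\eqref{eq:invariant} holds at $s$, and the stopping rule gives $|\widehat X-X_s|_2\le\sum_{t\ge s}2e_t=4e_s$. Hence $|\widehat X-\Xs|_2\le5\nu/\theta^2$. Finally, Lemma~\ref{lem:dev}(c) and the Cauchy--Schwarz inequality give $\nu^2\le2\|\calP_\Omega(N)\|_F^2/(pnm)$. Multiplying by $\sqrt{nm}$ proves~\eqref{eq:error}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:full}]
(a) Let $A$ be a local minimizer of $\rho$, and let $S$ attain the inner minimum. Put $Z=Y-S=\Xs+D$, where $D=S^\star-S\in\calS_{2\eps}$. The convex function $A'\mapsto\|Z-A'Z\|_F$ is at least $\rho(A')$, with equality at $A$. Hence $A$ minimizes it locally, and therefore globally, on $\calA$.

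By Lemma~\ref{lem:proj}, $\Delta=AZ-\Xs$ satisfies $\|\Delta\|_F\le\|D\|_F/5$. Comparing $S$ with $S^\star$ gives
\[
\tfrac45\|D\|_F\le\|D-\Delta\|_F=\rho(A)\le\|(I-A)\Xs\|_F=\|AD-\Delta\|_F\le\big(\tfrac1{150}+\tfrac15\big)\|D\|_F .
\]
Thus $D=0$ and $\rho(A)=0$.

(b) Put $H=\Xs+N-X_t$ and $D=\operatorname{clip}(H+S^\star)-H$, so that $Z_t=\Xs+D+N$. Clipping changes at most $2\lfloor\eps m\rfloor$ entries in each row and $2\lfloor\eps n\rfloor$ in each column. Hence $D\in\calS_{3\eps}$.

Let $a_i$ and $b_j$ be the clipping levels of $H+S^\star$. At uncorrupted positions we have $|D_{ij}|\le|H_{ij}|$. At corrupted positions we have $|D_{ij}|\le|H_{ij}|+\max\{a_i,b_j\}$. Row $i$ contains more than $\lfloor\eps m\rfloor$ uncorrupted positions with $|H_{ij}|\ge a_i$, so $\lfloor\eps m\rfloor a_i^2\le\|H_{i\cdot}\|^2$. The analogous bound holds for columns. The sum of $a_i^2+b_j^2$ over the corrupted positions is therefore at most $2\|H\|_F^2$, and $\|D\|_F\le(1+\sqrt2)\|H\|_F$. Lemma~\ref{lem:proj} gives
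\[
\|X_{t+1}-\Xs\|_F\le\tfrac12\|X_t-\Xs\|_F+\tfrac{33}2\|N\|_F ,
\]
and the claim follows by induction.
\end{proof}

\begin{remark}
Neither proof shows that $A$ is close to $P_U$. We bound only $(I-A)\Xs$, whose rows lie in $V$ for every $A$. This is why no spectral gap or condition number appears.
\end{remark}

\section{Conclusion}
A typical matrix of rank up to about $\sqrt n$ can be recovered in polynomial time from an order-optimal number of entries, even when a constant fraction of them is adversarial. Entrywise observations thus admit the same kind of rank-independent guarantee that restricted strong convexity provides for dense measurements. For larger ranks and full observation, the fraction $\sqrt n/r$ is achievable up to logarithms, and low-degree polynomials cannot go further. It remains open to find the largest admissible constant fraction, and to obtain these guarantees at a cost comparable to that of factored gradient descent.

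\appendices

\section{Proof of Proposition~\ref{prop:spread}}\label{app:spread}
For polynomials, write $\phi\preceq\psi$ if $\psi-\phi$ is SOS. Nonnegative quadratic forms are SOS, and products of SOS polynomials are SOS.

(a) Put $z=P_Ux$. Incoherence gives $z_i^2\preceq\mu r|x|_2^2$. Hence
\[
|z|_4^4\preceq\mu r|x|_2^2|z|_2^2\preceq\mu r|x|_2^4 .
\]

(b) Write $U$ as the column space of a standard Gaussian matrix $G\in\R^{n\times r}$ with rows $g_i$. Standard Gaussian tail bounds show that, with probability tending to one,
\begin{equation}\label{eq:gauss}
\lambda_{\min}(G^\T G)\ge n/4,\qquad\max_i\|g_i\|^2\le C(r+\log n).
\end{equation}
Then $(P_U)_{ii}\le4\|g_i\|^2/n$, which is the claimed incoherence.

Let $h_i\in\R^{r^2}$ be the vectorization of $g_ig_i^\T-I$. Then $\|\E h_ih_i^\T\|\le2$. We use the matrix Chernoff bound~\cite{tropp}. It states that a sum of independent positive semidefinite $d\times d$ matrices, each of norm at most $L$, has norm at least $t\ge M$ with probability at most $d(\mathrm eM/t)^{t/L}$, where $M$ bounds the norm of its expectation.

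Apply this bound to the matrices $h_ih_i^\T$, each set to zero when $\|g_i\|^2$ exceeds the bound in~\eqref{eq:gauss}. We may take $M=2n$ and $L=Cn/\log n$, since $(r+\log n)^2\le Cn/\log n$. It follows that $\|\avg_ih_ih_i^\T\|\le C$ with probability tending to one. As polynomials in $\xi\in\R^r$, we then have
\[
|G\xi|_4^4=\avg_i\big(\|\xi\|^2+\langle h_i,\xi\otimes\xi\rangle\big)^2\preceq2\|\xi\|^4+2\avg_i\langle h_i,\xi\otimes\xi\rangle^2\preceq C\|\xi\|^4 .
\]
Substitute $\xi=(G^\T G)^{-1}G^\T x$. Then $G\xi=P_Ux$, and $\|\xi\|^2\preceq4|x|_2^2$ by~\eqref{eq:gauss}. This proves (b). \hfill$\square$

\section{Proofs of Lemma~\ref{lem:dev} and Corollary~\ref{cor:completion}}\label{app:dev}
\begin{proof}[Proof of Lemma~\ref{lem:dev}]
Put $d=pm$ and $q=2\log n$. Since $d\ge C\log n$, Chernoff's bound gives (c), for all rows and columns, with probability at least $1-n^{-2}$.

Both sides of (a) are positively homogeneous in $(H,\tau)$. We express its left side by duality and split the dual vector into positive and negative parts. It is then enough to show that $\Psi\le\eps/2$, where
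\[
\Psi=\sup\Big|\avg_{i,j}(\omega_{ij}-1)\big(|z_iH_{ij}|-z_i\tau_i\big)_+\Big| .
\]
The supremum is over $z,\tau\ge0$ and $H=AG+F$, with $A\in\calA_n$, $F=FP_V$, and $|z|_2,|\tau|_2,|G|_2,|F|_2\le1$.

Let $\Xi_{ij}=\sigma_{ij}\omega_{ij}$, where the $\sigma_{ij}$ are independent random signs. We symmetrize and apply the contraction principle~\cite[Lemma~6.3 and Theorem~4.12]{lt}. The latter removes a $1$-Lipschitz function vanishing at zero from a Rademacher supremum, at the cost of a factor $2$ in $L^q$. Using it first for $(\cdot)_+$ and then for $|\cdot|$ gives
\[
\|\Psi\|_{L^q}\le C\Big\|\sup\big|\avg_{i,j}\Xi_{ij}z_iH_{ij}\big|\Big\|_{L^q}+C\Big\|\sup\big|\avg_{i,j}\Xi_{ij}z_i\tau_i\big|\Big\|_{L^q}.
\]
The constraint on the rows of $A$ gives
\[
\|\operatorname{diag}(z)AG\|_*\le\|\operatorname{diag}(z)A\|_F\|G\|_F\le\sqrt{\mu rnm}.
\]
Let $v_1,\dots,v_m\in\R^r$ be the rows of a basis matrix for $V$, scaled so that $\avg_jv_jv_j^\T=I$. Then $\|v_j\|^2\le\mu r$, and $F_{ij}=\langle f_i,v_j\rangle$ with $\avg_i\|f_i\|^2\le1$. Since $\avg_iz_i\|f_i\|\le1$ and $\avg_iz_i\tau_i\le1$, we obtain
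\begin{equation}\label{eq:three}
\|\Psi\|_{L^q}\le C\big(\|T_1\|_{L^q}+\|T_2\|_{L^q}+\|T_3\|_{L^q}\big),
\end{equation}
where
\[
T_1=\sqrt{\frac{\mu r}{nm}}\,\|\Xi\|,\qquad T_2=\max_i\big\|\avg_j\Xi_{ij}v_j\big\|,\qquad T_3=\max_i\big|\avg_j\Xi_{ij}\big| .
\]

Seginer's theorem~\cite[Theorem~1.1]{seginer} applies to a matrix with i.i.d.\ centered entries and to $q\le2\log n$. It bounds the $L^q$ norm of the spectral norm by a constant times that of the largest Euclidean norm of a row or column. Binomial tail bounds show that the latter is at most $C\sqrt{n/p}$ for $\Xi$. Hence $\|T_1\|_{L^q}\le C\sqrt{\mu r/d}$.

For $T_2$ and $T_3$ we use Talagrand's inequality~\cite[Chapter~12]{blm}. If $\xi_j$ are independent centered vectors with $\|\xi_j\|\le b$ and $\|\sum_j\E\xi_j\xi_j^\T\|\le s^2$, it gives
\[
\Big\|\,\big\|\textstyle\sum_j\xi_j\big\|\,\Big\|_{L^q}\le C\Big(\E\big\|\textstyle\sum_j\xi_j\big\|+s\sqrt q+bq\Big).
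\]
The maximum over $i$ costs a factor $n^{1/q}\le2$. Therefore
\[
\|T_2\|_{L^q}\le C\Big(\sqrt{\frac{r+q}d}+\frac{q\sqrt{\mu r}}d\Big),\qquad
\|T_3\|_{L^q}\le C\Big(\sqrt{\frac qd}+\frac qd\Big).
\]
By~\eqref{eq:rate} and~\eqref{eq:three}, we have $\|\Psi\|_{L^q}\le\eps/(2\mathrm e)$. Markov's inequality gives (a) with probability at least $1-n^{-2}$.

For the column counterpart, $T_1$ is unchanged, and $pn\ge d$ replaces $d$ in the other two bounds. For (b), take the supremum over $\|H\|_*\le\sqrt{\mu rnm}$. Symmetrization and contraction bound its $L^q$ norm by $C\|T_1\|_{L^q}$. A union bound over the four events completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:completion}]
Represent $U$ and $V$ by Gaussian matrices independent of $\Omega$. Let $\mathcal E$ be the event that the conclusions of Appendix~\ref{app:spread}(b), including~\eqref{eq:gauss}, hold for both. This event has high probability. On it, both subspaces are $K$-spread for a universal $K$, and $\mu$-incoherent with $\mu r=C(r+\log n)$.

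The proof of Theorem~\ref{thm:main} uses~\eqref{eq:rate} only through Lemma~\ref{lem:dev}. In the proof of that lemma, only the bound on $T_2$ needs more than $d\ge C(r+\log n)$. Let $g_j$ be the rows of the Gaussian matrix $G$ that spans $V$, and take $v_j=\sqrt m(G^\T G)^{-1/2}g_j$. On $\mathcal E$,
\[
T_2\le2\max_i\big\|\avg_j\Xi_{ij}g_j\big\| .
\]
Given $\Xi$, the $i$-th vector on the right is Gaussian with covariance $(d_i/d^2)I$, where $d_i$ is the number of observations in row $i$. Its $L^q$ norm over $\Xi$ and $G$ is thus at most $C\sqrt{(r+q)/d}$. Now apply~\eqref{eq:three} conditionally on the subspaces, integrate its $q$-th power over $\mathcal E$, and use Markov's inequality. The columns are treated in the same way.
\end{proof}

\section{Proof of Corollary~\ref{cor:pca}}\label{app:pca}
A $k\times r$ standard Gaussian matrix has norm at most $\sqrt k+\sqrt r+t$, except with probability $\mathrm e^{-t^2/2}$. Apply this to all sets of $k=\lfloor3\eps m\rfloor$ rows of a Gaussian matrix that spans $V$. Together with the first bound in~\eqref{eq:gauss}, which needs only $r\le cm$, a union bound shows that $P_V$ is $\eps$-damping with high probability when $\eps\le c$. The same holds for $P_U$.

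Part (a) follows by taking $\calA$ to be the set of all $\eps$-damping matrices. Part (b) follows from Proposition~\ref{prop:spread}(b) and Remark~\ref{rem:K4}. We now prove (c).

\smallskip\noindent\textbf{The convex set.} Put $k=\lfloor3\eps n\rfloor$ and $\eta=k/n$. Consider the following equations in $w,y\in\R^n$:
\begin{equation}\label{eq:axioms}
w_i^2-w_i=0,\qquad w_iy_i-y_i=0,\qquad\sum_iw_i-k=0,\qquad\|y\|^2-1=0 .
\end{equation}
A \emph{pseudo-expectation} is a linear functional $\pE$ on polynomials of degree at most $10$ in $(w,y)$ with three properties. It satisfies $\pE1=1$, it is nonnegative on squares, and it vanishes on multiples of the left sides of~\eqref{eq:axioms}. Define
\[
\calA=\big\{A:\ \|A\|\le1,\ \ \pE\|Ay\|^2\le150^{-2}\text{ for every pseudo-expectation }\pE\big\}.
\]
This set is compact and convex, because $\pE yy^\T$ is positive semidefinite. Its members are $\eps$-damping, because evaluation at a solution of~\eqref{eq:axioms} is a pseudo-expectation. It is tractable by the ellipsoid method, because maximizing over $\pE$ is a semidefinite program of polynomial size. It remains to show that $P_U\in\calA$.

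Let $G\in\R^{n\times r}$ be a standard Gaussian matrix that spans $U$, with rows $g_i$, and put $H_i=g_ig_i^\T-I$. Split the rows into $L$ groups of nearly equal size, where $L$ is a large constant. Let $G_a$ be the submatrix of group $a$. For two different groups $a$ and $b$, define
\[
M^{ab}_{(i,j),(i',j')}=\trace(H_iH_{i'}H_jH_{j'}),\qquad i,i'\in a,\quad j,j'\in b .
\]
We prove below that
\begin{equation}\label{eq:M}
\E\|M^{ab}\|\le C(n^2+nr^2)\log^4n .
\end{equation}
We may assume $r\le n/L$. By Gaussian norm bounds, Markov's inequality and the choice of $\eps$, the following then hold with high probability:
\[
\lambda_{\min}(G^\T G)\ge\frac n4,\qquad
\lambda:=\max_a\frac{\|G_a\|^2}n\le\frac CL\le1,\qquad
\kappa^2:=\frac{k^2}{n^4}\max_{a\ne b}\|M^{ab}\|\le\frac1{\log n}.
\]

\smallskip\noindent\textbf{The certificate.} Fix $\pE$. For a vector $u$ of polynomials, write $\|u\|_\sim=(\pE\|u\|^2)^{1/2}$. Let $y_a$ be the part of $y$ in group $a$, and let $W_a=\operatorname{diag}(w_i:i\in a)$. Put
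\[
u_a=\frac{G_a^\T y_a}{\sqrt n},\qquad\Sigma_a=\frac{G_a^\T W_aG_a}n,\qquad\eta_a=\frac1n\sum_{i\in a}w_i,\qquad Q_a=\Sigma_a-\eta_aI .
\]
Then $\|u_a\|_\sim^2\le\lambda\pE\|y_a\|^2\le1$. For every $u$ of degree at most two,
\begin{equation}\label{eq:facts}
\pE\langle u_a,u\rangle\le\big(\pE\langle u,\Sigma_au\rangle\big)^{1/2},\qquad
\|\Sigma_au\|_\sim\le\|u\|_\sim,\qquad
\|\eta_au\|_\sim\le\eta\|u\|_\sim .
\end{equation}
The first inequality is Cauchy--Schwarz, after replacing $y_a$ by $W_ay_a$. The second holds because $\lambda\le1$ and $1-w_i^2=(1-w_i)^2$ modulo~\eqref{eq:axioms}. The third holds because, modulo~\eqref{eq:axioms}, $\eta^2-\eta_a^2$ is a nonnegative combination of the squares $(w_iw_j)^2$.

For $a\ne b$, let $z=(w_iw_j)_{i\in a,j\in b}$. Then $\|Q_bQ_a\|_F^2=n^{-4}z^\T M^{ab}z$. The polynomials
\[
\|Q_bQ_a\|_F^2\|u_b\|^2-\|Q_bQ_au_b\|^2,\qquad\|M^{ab}\|\|z\|^2-z^\T M^{ab}z,\qquad k^2-\|z\|^2
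\]
are all SOS modulo~\eqref{eq:axioms}. Hence $\|Q_bQ_au_b\|_\sim\le\kappa$. The identity
\[
\Sigma_b\Sigma_a=Q_bQ_a+\eta_a\Sigma_b+\eta_b\Sigma_a-\eta_a\eta_bI
\]
and~\eqref{eq:facts} give $\|\Sigma_b\Sigma_au_b\|_\sim\le\kappa+3\eta$. Using the first inequality of~\eqref{eq:facts} twice, we find
\[
\pE\langle u_a,u_b\rangle\le\big(\pE\langle u_b,\Sigma_au_b\rangle\big)^{1/2}\le\big(\pE\langle\Sigma_au_b,\Sigma_b\Sigma_au_b\rangle\big)^{1/4}\le(\kappa+3\eta)^{1/4}.
\]
Therefore
\[
\pE\|P_Uy\|^2\le4\Big\|\sum_au_a\Big\|_\sim^2\le4\lambda+4L^2(\kappa+3\eta)^{1/4}.
\]
This is at most $150^{-2}$ if we first take $L$ large and then take $n$ large. Thus $P_U\in\calA$.

\smallskip\noindent\textbf{Proof of~\eqref{eq:M}.} We use the iterated noncommutative Khintchine inequality~\cite{hp,blnv}. Consider
\[
\sum_{s_1,\dots,s_q}g^{(1)}_{s_1}\cdots g^{(q)}_{s_q}A_{s_1\dots s_q},
\]
where the $g^{(t)}$ are independent standard Gaussian vectors, $q\le8$, and all dimensions are at most $n^2$. The inequality bounds the expected norm of this sum by $C\log^{q/2}n$ times the largest norm of a \emph{flattening}. A flattening is the block matrix obtained by adding each $s_t$ to either the row index or the column index.

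The same bound holds for Wick products ${:}g_{s_1}\cdots g_{s_q}{:}$ of a single Gaussian vector. Indeed, such a product equals $q^{q/2}$ times the conditional expectation of $g^{(1)}_{s_1}\cdots g^{(q)}_{s_q}$ given $g=q^{-1/2}\sum_tg^{(t)}$, so Jensen's inequality applies.

Write $(H_i)_{st}={:}g_{is}g_{it}{:}$ and expand the trace. Its indices form the cycle
\[
i,\ s_1,\ i',\ s_2,\ j,\ s_3,\ j',\ s_4,
\]
where each $s_t$ takes $r$ values and each of the eight edges is a Gaussian variable. By Wick's formula, $M^{ab}$ is a sum of a bounded number of terms. In each term, some edges at $i$ are paired with edges at $i'$, and some edges at $j$ are paired with edges at $j'$. A pairing identifies the corresponding endpoints. The unpaired edges form a Wick product.

In a flattening, $i$ and $j$ lie on the row side, and $i'$ and $j'$ lie on the column side. Each unpaired edge places both its endpoints on the side assigned to it. Up to zero rows and columns, the flattening is a tensor product with one factor for each distinct index. An index with $\ell$ values contributes norm $1$ if it lies on both sides, $\sqrt\ell$ if it lies on one side, and $\ell$ if it lies on neither. There are three cases.

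\emph{No edges are paired.} Each of the four paths $(i,s_1,i')$, $(i',s_2,j)$, $(j,s_3,j')$ and $(j',s_4,i)$ contains an index that lies on both sides. If at least two of $i,i',j,j'$ lie on both sides, the norm is at most $nr^2$. If exactly one does, then so do at least two of the $s_t$, and the norm is at most $n^{3/2}r$. If none does, then all the $s_t$ do, and the norm is at most $n^2$.

\emph{Edges are paired in one group only}, say at $i$ and $i'$. Then $i=i'$ lies on both sides. The path $(j,s_3,j')$ contributes at most $n$. The indices $s_2$ and $s_4$ still lie on unpaired edges, so each contributes at most $\sqrt r$. The index $s_1$ contributes at most $r$. The norm is at most $nr^2$.

\emph{Edges are paired in both groups.} Then $i=i'$ and $j=j'$ lie on both sides. If $s_2$ or $s_4$ lies on neither side, the pairings at $i$ and $i'$ must identify $s_2$ with $s_4$. These two indices therefore contribute at most $r$ together in all cases. Each of $s_1$ and $s_3$ contributes at most $r$. The norm is at most $r^3\le nr^2$.

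Since $n^{3/2}r\le n^2+nr^2$, this proves~\eqref{eq:M}. \hfill$\square$

\section{Proof of Proposition~\ref{prop:lowdeg}}\label{app:lowdeg}
We follow the Hermite calculation of~\cite{maowein}. Put $\beta=\eps/2$. Under $\mathbb P_1$ we can write $Y=HH^\T$ with $H=[v\ G]O$, where $O$ is an independent uniformly random orthogonal matrix. Let $u$ be the first row of $O$. Given $u$, the rows of $H$ are independent. Each is distributed as $v_i$ along $u$ and is standard Gaussian orthogonally to $u$. Under both distributions, $\phi$ is a polynomial of degree at most $2D$ in $H$.

Let $\psi_k$ be the orthonormal Hermite polynomials, and put $h_k=\E\psi_k(v_1)$. Then $h_0=1$, $h_2=0$, and $h_k=0$ for odd $k$. For $\ell\ge2$,
\[
|h_{2\ell}|=\frac{(2\ell-1)!!}{\sqrt{(2\ell)!}}\,\Big|\beta\big(\beta^{-1}-1\big)^\ell+(1-\beta)(-1)^\ell\Big|\le2\beta^{1-\ell}.
\]
Expanding $\phi$ in Hermite polynomials gives $\E_1\phi=\E_0[\Lambda\phi]$, where
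\[
\Lambda=\E_u\sum_{k_1+\dots+k_n\le2D}\ \prod_{i=1}^nh_{k_i}\psi_{k_i}(\langle H_{i\cdot},u\rangle).
\]
Let $u'$ be an independent copy of $u$. For a standard Gaussian vector $g$, the expectation of $\psi_k(\langle g,u\rangle)\psi_{k'}(\langle g,u'\rangle)$ over $g$ is $\langle u,u'\rangle^k$ if $k=k'$, and zero otherwise. Moreover, for $\ell\le D$,
\[
\E\langle u,u'\rangle^{2\ell}\le(2\ell-1)!!\,r^{-\ell}\le(D/r)^\ell .
\]
The hypotheses $\eps r\ge8D\sqrt n$ and $r\le n$ imply $D/(r\beta^2)\le1/2$. Consequently,
\[
\E_0\Lambda^2\le\Big(1+4\beta^2\sum_{\ell\ge2}\Big(\frac D{r\beta^2}\Big)^\ell\Big)^n\le\exp\Big(\frac{32nD^2}{\eps^2r^2}\Big)\le1+\frac{64nD^2}{\eps^2r^2}.
\]
Since $\E_0\Lambda=1$, the Cauchy--Schwarz inequality gives
\[
|\E_1\phi-\E_0\phi|^2\le(\E_0\Lambda^2-1)\operatorname{Var}_0\phi ,
\]
which is the claim. \hfill$\square$

\end{document}
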